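# Hypertranscendence of Poincaré functions in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Ritt, a transcendental Poincaré function of a rational map in one variable satisfies no algebraic differential equation, unless it comes from the exponential or from an elliptic function. Here we solve the same problem for all rational maps in two variables. A Poincaré function that satisfies an algebraic differential equation is algebraic over exponential, Weierstrass and abelian functions of polynomial arguments. If the map preserves no web, the two coordinates of a Zariski dense Poincaré curve are differentially independent. This applies to the stable and unstable manifolds of every Hénon map.

## 1. Introduction

The subject of this article is the class of meromorphic functions on $\mathbb C$ that have a multiplication theorem in two unknowns,
$$
\psi_1(qt)=R_1(\psi_1(t),\psi_2(t)),\qquad \psi_2(qt)=R_2(\psi_1(t),\psi_2(t)), \tag{P}
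$$
where $|q|>1$ and $R_1,R_2$ are rational. More generally, we consider a rational self-map $f$ of a projective surface $S$ and an entire curve $\psi\colon\mathbb C\to S$ with $\psi(qt)=f(\psi(t))$. Such a curve is a *Poincaré curve*. The rational functions of $S$, evaluated along $\psi$, are the *Poincaré functions in dimension two*. We determine which of them are differentially algebraic.

Let us call a function *classical* if it is algebraic over a field generated by $t$ and by finitely many functions of the form
$$
e^{p(t)},\qquad \wp(p(t)),\qquad \zeta(p(t)),\qquad \varsigma(p(t)),\qquad \Phi(p_1(t),p_2(t)).
$$
Here $p,p_1,p_2$ are polynomials in a root of $t$, the functions $\wp,\zeta,\varsigma$ are the Weierstrass $\wp$, zeta and sigma functions of a lattice, and $\Phi$ is an abelian function of two variables. The main result needs no hypothesis on the map or on the multiplier $q$ beyond $|q|>1$.

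**Theorem 4.4.** *A Poincaré function in dimension two satisfies an algebraic differential equation if and only if it is classical.*

For most maps the proof gives more: there is no differential relation at all between the two coordinates of $\psi$ (Theorem 4.2). For Hénon maps this reads as follows.

**Corollary 4.6.** *Let $P$ be a polynomial of degree at least two, $a\neq 0$ and $|q|>1$. If $y$ is a nonconstant meromorphic solution on $\mathbb C$ of*
$$y(q^2t)=P(y(qt))-a\,y(t),$$
*then $y(t)$, $y(qt)$ and all their derivatives are algebraically independent over $\mathbb C(t)$.*

The problem goes back to H. Poincaré [21]. In 1890 he constructed meromorphic solutions of systems like (P), in any number of unknowns, and presented them as a new class of transcendents. In 1926 J. F. Ritt [23] found all the differentially algebraic ones in the case of one unknown.

**Theorem (Ritt, [23]).** *Let $R\in\mathbb C(u)$ with $R(0)=0$ and $R'(0)=q$, $|q|>1$. If the solution $u=t+\cdots$ of $u(qt)=R(u(t))$ is differentially algebraic, then it is a homographic function of one of*
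$$t,\quad e^{s},\quad \cos(s+\beta),\quad \wp(s+\beta),\quad \wp^2(s+\beta),\quad \wp^3(s+\beta),\quad \wp'(s+\beta),$$
*where $s=\alpha t^r$ and $r$ is a positive rational number.*

P.-G. Becker and W. Bergweiler [2] extended this to the other conjugacies of one-variable dynamics. G. Casale [9] interpreted it through the Galois groupoid of B. Malgrange [19], and L. Di Vizio and G. Fernandes [14] gave a proof by difference Galois theory. For systems, the linear case is understood. Building on [16], B. Adamczewski, T. Dreyfus and C. Hardouin [1] treated linear equations with rational coefficients. E. de Shalit, C. Hardouin and J. Roques [11] treated elliptic coefficients when $q$ is an integer.

Less was known for nonlinear systems. S. Nishioka [20] showed that some of Poincaré's functions cannot be expressed by solutions of linear or first order *difference* equations. On the differential side, M. Brunella [5] proved that Hénon maps preserve no foliation. S. Cantat and C. Favre [7], then C. Favre and J. V. Pereira [15], classified the surface maps that preserve one. These results concern equations of order one for the curve $\psi$. We know of no earlier result excluding equations of all orders for Hénon maps.

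Our method is to compute the Galois groups of the lifts of $f$ to the frame bundles of $S$. This is the description of Malgrange's groupoid used for vector fields in [4]. When $f$ preserves no web, we meet Lie's alternative for primitive pseudogroups of the plane: either the groups are transitive on jets of immersed curves, or $f$ preserves a flat projective structure. The main point is to exclude the second possibility. Reduction modulo primes shows that the structure has regular singularities. The curve $\psi$ itself then bounds its monodromy, by a theorem of B. Cadorel, Y. Deng and K. Yamanoi [6]. When $f$ preserves a web, [7, 15] reduce the problem to fibred maps, which we analyse directly. This reduction is special to surfaces, and we make no claim in dimension three or more.

### 1.1. Organization of the paper

In §2 we introduce Poincaré fields and the form of difference Galois theory that we use. In §3 we treat the maps that preserve a fibration. In §4 we treat the remaining maps and deduce the main results. Both §3 and §4 rely on a theorem on invariant flat connections, proved in Appendix A.

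### 1.2. Notation and conventions

We fix a determination of $\log q$. We denote by $\mathbb F$ the algebraically closed field of convergent Puiseux series in $t$, and by $\sigma$ its automorphism $t^r\mapsto q^rt^r$. For $K\subset\mathbb F$, we denote by $\bar K$ the algebraic closure of $K$ in $\mathbb F$.

Since $|q|>1$, every solution of $\sigma\xi=c\,\xi$ with $c\in\mathbb C$ is a monomial. In particular, the fixed field of any power of $\sigma$ is $\mathbb C$. We freely replace $q$ by one of its powers and $t$ by one of its roots.

For a variety $Z$ defined over $\mathbb F$, we write $\sigma Z$ or $Z^\sigma$ for the variety obtained by applying $\sigma$ to its equations. We abbreviate "differentially algebraic" to *D-algebraic*. The D-algebraic elements form an algebraically closed subfield of $\mathbb F$, stable by $\sigma$. It contains the classical functions.

## 2. Poincaré fields

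### 2.1. Definition and examples

**Definition 2.1.** A *Poincaré field* is a finitely generated extension $K$ of $\mathbb C$ inside $\mathbb F$ with $\sigma K\subset K$. Its *dimension* is its transcendence degree. It is *D-algebraic* if all its elements are.

Write $K=\mathbb C(S)$ with $S$ smooth and projective. Then $\sigma=f^*$ for a dominant rational self-map $f$ of $S$. The inclusion $K\subset\mathbb F$ is a Zariski dense germ of curve $\psi$ with $\psi(qt)=f(\psi(t))$. This equation enlarges the disc of meromorphy by the factor $|q|$. Hence the elements of $K$ are meromorphic on the whole plane in some root of $t$.

Conversely, every Poincaré function in dimension two belongs to a Poincaré field of dimension at most two. Note also that $K$ is algebraic over $\sigma K$, so $\sigma\bar K=\bar K$.

**Remark 2.2.** Suppose that $f$ lifts to a self-map $f'$ of a finite cover $S'$ of $S$. The rule $\iota\mapsto\sigma^{-1}\circ\iota\circ f'^*$ maps the finite set of $K$-embeddings $\mathbb C(S')\to\mathbb F$ to itself, so it has a periodic point. Thus $\mathbb C(S')$ is a Poincaré field for a power of $q$.

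**Example 2.3.** The formulas
$$\zeta(2t)=2\zeta(t)+\frac{\wp''(t)}{2\wp'(t)},\qquad \varsigma(2t)=-\wp'(t)\,\varsigma(t)^4$$
show that $\mathbb C(\wp,\wp',\zeta)$ and $\mathbb C(\wp,\wp',\varsigma)$ are Poincaré fields of dimension two. So are $\mathbb C(e^t,e^{t+t^2})$ and the function field of an abelian surface, restricted to a Zariski dense one-parameter subgroup. Hence every kind of function in the definition of "classical" occurs.

**Lemma 2.4.** *Let $K=\mathbb C(T)$ be a Poincaré field, where $T$ is an abelian surface or $(\mathbb C^*)^2$ and $f$ is an affine map of $T$. Then the elements of $K$ are classical.*

*Proof.* Write $\psi=c\cdot\exp_T\xi$, where $\xi$ is a vector of Puiseux series vanishing at $0$. Here $c$ is constant in the first case and a pair of monomials in the second. Then $\sigma\xi=L\xi$, where $L$ is the linear part of $f$. So $t^r$ appears in $\xi$ only if $q^r$ is an eigenvalue of $L$. ∎

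We call *standard* the Poincaré fields
$$\mathbb C(s),\qquad \mathbb C(e^s),\qquad \mathbb C(\wp(s),\wp'(s)),\qquad\text{where } s=\alpha t^r,\ r\in\mathbb Q_{>0}.$$
For these we put $Q=q^r$ and $\partial=d/ds$, so that $\partial\sigma=Q\sigma\partial$. The last two are called *periodic*. Their group of periods $\Lambda$ satisfies $Q\Lambda\subset\Lambda$.

**Proposition 2.5 (Ritt).** *A D-algebraic Poincaré field $k$ of dimension one is contained in a standard field.*

*Proof.* The map $f$ has infinite order, so the genus of $k$ is at most one. In genus one, the proof of Lemma 2.4 applies and $\xi$ is a monomial.

In genus zero, write $k=\mathbb C(u)$ with $u(0)=0$ and $\sigma u=R(u)$. Then $R(0)=0$ and $|R'(0)|>1$. If $U$ is the normalized Poincaré function of $R$, then $U^{-1}(u)$ is an eigenvector of $\sigma$, hence a monomial. Thus $U$ is D-algebraic and Ritt's theorem applies. In the periodic cases take for $\Lambda$ the full group of periods of $u$ as a function of $s$. The functional equation gives $Q\Lambda\subset\Lambda$. ∎

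### 2.2. Galois correspondence

Let $K$ be a Poincaré field, $\Gamma$ a complex linear algebraic group and $A\in\Gamma(K)$. Let $W$ be a complex variety on which $\Gamma$ acts. A closed subvariety $Z$ of $W$, defined over $K$, is *invariant* if $\sigma Z=AZ$.

**Proposition 2.6.** *There are an algebraic subgroup $G\subset\Gamma$ and an element $g\in\Gamma(\bar K)$ with the following property. For every $W$, the invariant subvarieties are exactly the $gZ_0$, where $Z_0\subset W$ is closed, defined over $\mathbb C$ and stable by $G$.*

*Proof.* This is Picard–Vessiot theory over the inversive field $K_\infty=\bigcup_n\sigma^{-n}K$, whose field of constants is $\mathbb C$. A minimal nonempty invariant subvariety $\mathcal P\subset\Gamma$ is the spectrum of a Picard–Vessiot ring of $\sigma X=AX$. It is a torsor under the Galois group $G$ [22, Theorem 1.13]. Take $g\in\mathcal P(\bar K)$.

If $Z_0$ is stable by $G$, then $gZ_0=\mathcal PZ_0$ is invariant. Conversely, if $Z$ is invariant, then $\{(p,w):pw\in Z\}\subset\mathcal P\times W$ is defined by difference ideals. The Picard–Vessiot ring is simple, so these ideals are generated by functions on $W$ (see [22, Lemma 1.11] and its proof). The set is therefore $\mathcal P\times Z_0$, with $Z_0$ stable by $G$.

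Finally, by iterating $Z=A^{-1}\sigma Z$, we see that an invariant subvariety defined over $K_\infty$ is defined over $K$. ∎

We call $G$ the *Galois group* of $A$. A fixed point of $G$ in $W$ gives a solution $w\in W(K)$ of $\sigma w=Aw$. We shall use repeatedly that a reductive group of affine transformations of an affine space has a fixed point. A point of $W(\bar K)$ is called *periodic* if it is periodic for the bijection $\sigma^{-1}\circ A$.

**Lemma 2.7.**

(a) *If $\eta\in W(\mathbb F)$ satisfies $\sigma\eta=A\eta$, its Zariski closure over $K$ is invariant.*

(b) *There is a periodic point in $W(\bar K)$ if and only if $G$ has a finite orbit in $W$. Every periodic point is defined over a Poincaré field that is finite over $K$.*

*Proof.* Let $O\subset W(\mathbb F)$ be finite with $\sigma O=AO$, and let $Z$ be its closure over $K$. Then $AZ$ is the closure of $\sigma O$ over $K$, so $AZ\subset\sigma Z$. The decreasing sequence $(\sigma^{-1}A)^nZ$ is stationary, so equality holds. This proves (a).

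For (b), apply this to the orbit of a periodic point and use Proposition 2.6. The splitting field of a finite invariant subvariety is stable by $\sigma$. ∎

## 3. Poincaré fields fibred over a curve

In this section $k$ is a D-algebraic Poincaré field of dimension one. The elements of $\bar k$ are classical. By Proposition 2.5, we may replace $k$ by a standard field whenever needed.

### 3.1. Affine and monomial equations

For $k=\mathbb C(s)$ we use [1, Theorem 1.2]: *a D-algebraic Puiseux series that satisfies a linear $Q$-difference equation over $\mathbb C(s)$ is a rational function of a root of $s$.* For periodic fields we need two lemmas, in the spirit of [16]. When $k$ is elliptic and $Q$ is an integer, linear equations are studied in [11].

**Lemma 3.1.** *Let $k$ be periodic, $c\in\mathbb C^*$ and $b\in k$. Suppose that the system*
$$\sigma w_j=Q^{-j}(c\,w_j+\partial^jb),\qquad 0\le j\le n, \tag{3.1}$$
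*has a nonempty proper invariant subvariety in $\mathbb A^{n+1}$. Then one of its equations has a solution in $k$.*

*Proof.* The Galois group $G$ lies in a product of $n+1$ affine groups of the line. Let $N$ be its subgroup of translations and $\chi_0,\dots,\chi_n$ its linear parts.

These characters are distinct. Otherwise some nonzero $h\in k$ would satisfy $\sigma h=Q^ih$ with $i\neq0$. Then $h$ would be a multiple of $s^i$, which is not periodic.

Hence $N$ is a sum of coordinate axes. Since $G$ is not transitive, some axis $j$ is missing. Then $G$ acts on the $j$-th line through the diagonalizable group $G/N$, so it has a fixed point there. ∎

**Lemma 3.2.** *Let $k$ be periodic and let $w\in\mathbb F$ satisfy $\sigma w=cw+b$. Suppose that $w$ is D-algebraic, or that one of the equations (3.1) has a solution in $k$. Then*
$$w=w_0+c_0\,\zeta(s)+p(s), \tag{3.2}$$
*where $w_0\in k$, $c_0\in\mathbb C$, and $p$ is a finite linear combination of rational powers of $s$. In the exponential case $c_0=0$.*

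*Proof.* The derivatives of $w$ satisfy (3.1). By Lemmas 2.7 and 3.1, the first hypothesis implies the second. Let $r\in k$ solve the $j$-th equation. Then $\partial^jw-r$ is a monomial.

The field $k(w)$ is a Poincaré field, so $w$ is meromorphic in a root of $s$. Hence at every $s\neq0$ the principal part of $r$ is the $j$-th derivative of a principal part. By periodicity this holds at $s=0$ too.

We can therefore find $w_1$ such that $r-\partial^jw_1$ is an entire element of $k$. In the elliptic case take a combination of the functions $\zeta(s-s_i)$ and their derivatives, which lies in $k+\mathbb C\zeta$. In the exponential case use $1/(e^{s-s_i}-1)$ instead.

An entire element of $k$ is a constant or a Laurent polynomial in $e^s$. Its nonconstant terms can be absorbed into $w_1$. Then $\partial^j(w-w_1)$ is a constant plus a monomial, which gives (3.2). ∎

**Proposition 3.3.** *Let $k$ be standard. Let $y\in\mathbb F^*$ be D-algebraic, with $\sigma y=ay^d$, where $a\in k^*$ and $d\in\mathbb Z\setminus\{0\}$. Then $y$ is classical. If moreover $k$ is periodic and $d=1$, then $y=s^\gamma h$ with $\gamma\in\mathbb Q$ and $h\in\bar k$.*

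*Proof.* The function $w=\partial y/y$ satisfies
$$Q\,\sigma w=d\,w+\partial a/a. \tag{3.3}$$
A meromorphic function on the plane with rational logarithmic derivative is a rational function times the exponential of a polynomial. Together with [1], this settles the case $k=\mathbb C(s)$.

Let $k$ be periodic, and write $w$ as in (3.2). At $s\neq0$, the function $w_0+c_0\zeta$ has only simple poles with integer residues. By periodicity of its principal parts, the same holds at $0$.

In the elliptic case it follows that $w_0+c_0\zeta=\sum n_i\zeta(s-s_i)+\text{const}$, with $n_i\in\mathbb Z$. So $y/\prod\varsigma(s-s_i)^{n_i}$ has a logarithmic derivative that is rational in a root of $s$, and $y$ is classical.

In the exponential case put $u=e^s$. By (3.3), the function $Q\sigma w_0-d\,w_0-\partial a/a$ is periodic and is a finite sum of powers of $s$. So it is constant. Now $\partial a/a$ is finite at $u=0$ and $u=\infty$, while $\sigma$ multiplies by $|Q|\geq2$ the larger of the orders of the poles at these two points. Hence $w_0$ is finite at both. Thus $w_0=\partial h_0/h_0+\text{const}$ with $h_0\in\mathbb C(u)$, and again $y$ is classical.

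Suppose now that $d=1$. In the elliptic case, the residues of $Q\zeta(Qs)-\zeta(s)$ in a period parallelogram add up to $|Q|^2-1\neq0$. Taking a parallelogram away from $0$ in (3.3), we get $c_0=0$.

In both cases $Q\sigma p-p$ is now constant, so $p=\gamma/s+\text{const}$. The residue of $w$ at $0$ is rational, so $\gamma\in\mathbb Q$. The function $h=s^{-\gamma}y$ is meromorphic in $s$, and $\partial h/h\in k$. Hence $h(s+\omega)=\chi(\omega)h(s)$ for a character $\chi$ of $\Lambda$.

Since $\sigma h/h\in k$, this character is trivial on $(Q-1)\Lambda$. So a power of $h$ is periodic. In the exponential case $h$ is a multiple of $e^{cs}h_0$ for some constant $c$. In both cases this power of $h$ lies in $k$. ∎

**Proposition 3.4.** *If $y\in\mathbb F$ is D-algebraic and $\sigma y=ay+b$, with $a\in k^*$ and $b\in k$, then $y$ is classical.*

*Proof.* By [1], we may assume that $k$ is periodic and $y\notin\bar k$. Let $Z$ be the closure over $k$ of the $n$-jet $y(s+\varepsilon)\bmod\varepsilon^{n+1}$. It is invariant, and its dimension is bounded independently of $n$.

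Consider the $(n-1)$-jets $\partial_\varepsilon\log(\eta-\eta')$, for $\eta,\eta'\in Z$ with $\eta(0)\neq\eta'(0)$. Their closure is nonempty and has dimension at most $2\dim Z$. It is invariant for the system (3.1) associated with $Q\sigma w=w+\partial a/a$. For large $n$, Lemma 3.1 gives $j$ and $r\in k$ with
$$Q^{j+1}\sigma r-r=\partial^j(\partial a/a).$$
The left side has no term in $s^{-j-1}$, so $a(0)\neq0,\infty$.

The convergent product $y_1=\prod_{i\geq1}a(Q^{-i}s)/a(0)$ satisfies $\sigma y_1=(a/a(0))\,y_1$. Lemma 3.2 applies to $\partial y_1/y_1$, so $y_1$ is D-algebraic. By Proposition 3.3, we get $a=c\,\sigma h/h$ with $c\in\mathbb C^*$ and $h\in\bar k$.

Replace $k$ by a standard field containing the Poincaré field $k(h)$. Then $w=y/h$ satisfies $\sigma w=cw+b/\sigma h$, and Lemma 3.2 concludes. ∎

### 3.2. Fibres of positive genus

For the rest of §3, $K$ is a D-algebraic Poincaré field of dimension two in which $k$ is algebraically closed. Thus $K=k(C)$ for a smooth projective curve $C$ over $k$. Its generic point $P\in C(\mathbb F)$ satisfies $\sigma P=\phi(P)$, where $\phi\colon C\to C^\sigma$ is a $k$-morphism of some degree $d\geq1$. To prove that $K$ is classical, it is enough to find one classical element in $\bar K\setminus\bar k$.

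**Lemma 3.5.** *Let $j\in\mathbb F$. If the elliptic curves with invariants $j$ and $\sigma j$ are isogenous, then $j\in\mathbb C$.*

*Proof.* Pull back by $j$ the hyperbolic area form of the modular curve. Modular correspondences are local isometries, so the pull-back is invariant by $t\mapsto qt$. It has finite mass near $0$, because $j$ is meromorphic in a root of $t$. Hence it vanishes. ∎

**Proposition 3.6.** *The genus of $C$ is at most one. If it is one, then $K$ is classical.*

*Proof.* Suppose that the genus is at least two. Then $\phi$ is an isomorphism, so the moduli point of $C$ is fixed by $\sigma$. Hence $C$ is isomorphic over $\bar k$ to a complex curve $C_0$. The images of $P$ under the finitely many isomorphisms form a subset of $C_0(\mathbb F)$ that is stable by $\sigma$. These images are therefore constant. This is absurd, since $P$ is not algebraic over $k$.

Suppose that the genus is one, and let $J$ be the Jacobian of $C$. Choose a $k$-rational divisor $D$ of degree $m>0$, and put $P_1=[mP-D]\in J(K)$. Then
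$$\sigma P_1=\phi_*P_1+B,\qquad B\in J^\sigma(k).$$
By Lemma 3.5, $J$ has constant invariant.

Let $\ell\geq3$ be a prime not dividing $d$. Since $\sigma(J[\ell])=\phi_*J[\ell]$, the field $k(J[\ell])$ is a Poincaré field. Over it, $J$ is isomorphic to a complex elliptic curve $E$, because the automorphisms of $E$ act faithfully on $E[\ell]$.

Enlarge this field to a standard one. Then $B$ is a morphism from a rational or elliptic curve to $E$, so $B=\exp_E(b_0+b_1s)$. Write $P_1=\exp_E(c+\xi)$ with $\xi(0)=0$. We get $\sigma\xi=\alpha\xi+b_1s$ for some $\alpha\in\mathbb C$. So $\xi$ has at most two terms, and $P_1$ has classical coordinates. ∎

### 3.3. Rational fibres, degree one

If $C$ has genus zero, Tsen's theorem gives $K=k(y)$ and $\sigma y=\phi(y)$ with $\phi\in k(Y)$. We take $k$ standard. The next proof uses, at the level of jets, the alternative given by Cassidy's theorem [10]: a simple Galois group is either full on all jets or compatible with a connection.

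**Proposition 3.7.** *If $d=1$, then $y$ is classical.*

*Proof.* Suppose that $\phi\in\mathrm{PGL}_2(k)$ has a periodic point in $\mathbb P^1(\bar k)$. By Lemma 2.7, after enlarging $k$ and replacing $q$ by a power, the equation is affine in a suitable coordinate. Then Proposition 3.4 applies. So assume that there is no periodic point. We shall reach a contradiction.

The jet $\eta=y(s+\varepsilon)$ satisfies $\sigma\eta(\varepsilon)=\phi_{s+\varepsilon/Q}(\eta(\varepsilon/Q))$. This is an equation in the group
$$\mathrm{PGL}_2(\mathbb C[\varepsilon]/\varepsilon^{n+1})\rtimes\mathbb C^*,$$
where $\mathbb C^*$ rescales $\varepsilon$. Let $G$ be its Galois group and $G_1$ the image of $G$ at order one. Every proper algebraic subgroup of $\mathrm{PGL}_2$ has a finite orbit in $\mathbb P^1$. So $G$ maps onto $\mathrm{PGL}_2$, and $G_1\cap\varepsilon\,\mathfrak{sl}_2$ is either $0$ or $\varepsilon\,\mathfrak{sl}_2$.

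In the second case, brackets give all the $\varepsilon^j\mathfrak{sl}_2$, so $G$ is transitive on $n$-jets. By Lemma 2.7, $y,\dots,\partial^ny$ are then algebraically independent over $k$. This is false for large $n$.

Hence $G_1$ is reductive. It therefore fixes a point in the affine space of Riccati equations $y'=\alpha+\beta y+\gamma y^2$. So $f$ preserves a Riccati equation $\partial Y=\rho(Y)$ over $k$. The bracket with $\partial+\rho\,\partial_Y$ defines a connection $M$ on $\mathfrak{sl}_2(k)$, and $\mathrm{Ad}\,\phi\colon M\to M^\sigma$ is a horizontal isomorphism.

We claim that $M\otimes\bar k$ contains a periodic line. If $k$ is periodic, no nonzero differential $h\,ds^i$ with $i\geq1$ is invariant, since $h$ would be a multiple of $s^{-i}$. So Theorem A.1 gives the claim. If $k=\mathbb C(s)$, we use [24, Theorem 2]: *a linear $Q$-difference system that is compatible with a linear differential system is equivalent over $\mathbb C(s)$ to a constant one.* An eigenvector gives the claim.

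This line is spanned by a vector field on $\mathbb P^1$. Its zeros are periodic points, a contradiction. ∎

### 3.4. Rational fibres, higher degree

Let $d\geq2$. In this subsection a prime denotes $\partial/\partial y$, and $\mathcal S\phi$ is the Schwarzian derivative with respect to $y$. The argument is a relative version of the one-variable argument of [9, 23].

**Lemma 3.8.** *One of the following holds.*

(a) *There is a derivation $v=\partial+\rho\,\partial_y$ of $k(y)$ with $v\sigma=Q\sigma v$.*

(b) *There is $r\in k(y)$ with $r=\phi'^2\,\sigma r+\mathcal S\phi$.*

*Proof.* Consider the ring $K[Y_1,Y_2,\dots]$, with the total derivative $D$ extending $\partial$ by $Dy=Y_1$ and $DY_j=Y_{j+1}$. Extend $\sigma$ by
$$\sigma Y_j=Q^{-j}D^j\phi=Q^{-j}\phi'\,Y_j+\text{terms of lower order}.$$
Give $Y_j$ the weight $j$. Then $\sigma$ preserves the highest weight of a polynomial. Call $F$ *semi-invariant* if $\sigma F=cF$ with $c\in K^*$.

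An irreducible equation $F$ of least order satisfied by $y$ divides $\sigma F$, so it is semi-invariant. Now choose any semi-invariant $F\notin K$ of least order $n$. Its leading coefficient in $Y_n$ is semi-invariant, hence belongs to $K$. Its derivatives with respect to $Y_n$ are also semi-invariant. So we may assume that $F=Y_n+\text{terms of lower order}$, and then $c=Q^{-n}\phi'$. If $n=1$, this is (a).

Let $n\geq2$. We first note two sufficient conditions for (b). An invariant affine connection, that is, a solution of $b=\phi'\sigma b+\phi''/\phi'$, gives (b) with $r=b'-b^2/2$. A nonzero differential $a\,dy^m$ with $m\geq1$ that is invariant up to a constant gives such a connection, namely $b=a'/(ma)$.

Let $F_0$ be the part of $F$ of highest weight. If $F_0=aY_1^m$, then $m\geq2$ and $a\,dy^{m-1}$ is invariant up to a constant. So we may assume that $F_0$ involves some $Y_j$ with $j\geq2$.

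Let $\Delta_l$ be the group of $l$-jets of automorphisms of $(\mathbb C,0)$, with $l=\max(n,3)$, and let $N_l$ be its unipotent radical. Let $G\subset\Delta_l$ be the Galois group over $K$ of the Taylor expansion of $\phi$ in $y$. Write $G_i$ for its image in $\Delta_i$.

The equation $F_0=0$ defines a nonempty proper invariant subvariety of $\Delta_l/\mathbb C^*$, the space of immersed jets up to scaling. Since $N_l$ is transitive on this space, $G\not\supset N_l$. The abelianization of $N_l$ is $N_3$, so $G_3\not\supset N_3$.

If $G_1$ is finite, there is an invariant differential $a\,dy^m$. Otherwise $G_1=\mathbb C^*$. The second derivative and the Schwarzian identify $N_3$ with $\mathbb C^2$, on which $G_1$ acts with distinct weights. So one of them vanishes on $G_3\cap N_3$. Then $G$ acts through $\mathbb C^*$ on the line of affine connections or on the line of projective connections. A fixed point gives (b). ∎

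**Proposition 3.9.** *If $d\geq2$, then $K$ is classical.*

*Proof.* Let $\tilde\phi=\sigma^{-1}\circ\phi$ act on $\mathbb P^1(\bar k)$, and let $e_x$ be the ramification index of $\phi$ at $x$. We shall prove that one of the following holds.

(i) There is a set $\Sigma$ of two points with $\tilde\phi^{-1}\Sigma=\Sigma$.

(ii) After a homographic change of $y$ over $\bar k$, the map $\phi$ has constant coefficients.

This suffices. In case (i), $k(\Sigma)$ is a Poincaré field over which the equation becomes $\sigma y=ay^{\pm d}$, and Proposition 3.3 applies. In case (ii), $\mathbb C(y)$ is a Poincaré field and Proposition 2.5 applies.

*Suppose that Lemma 3.8(a) holds.* For a local coordinate $z$ at $x$, let $\iota_x\geq0$ be the order of the pole of $vz/z$. It does not depend on $z$, and $\iota_x=e_x\,\iota_{\tilde\phi x}$. Only finitely many points have $\iota_x\geq2$.

The sum of the numbers $\iota_x-1$ over these points is at least $d$ times itself. So there are no such points, and $\partial Y=\rho(Y)$ is a Riccati equation. Its set of algebraic solutions is $\Sigma=\{\iota_x=0\}$. This set is totally invariant and contains all the critical points of $\phi$, of which there are at least two.

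If $\Sigma$ has exactly two points, we have (i). Otherwise send three of them to $0,1,\infty$. Then $vy=0$, so $v(\phi(y))=0$, and we have (ii).

*Suppose that Lemma 3.8(b) holds.* Regard $r$ as a projective connection on $\mathbb P^1$. Let $\iota_x\geq0$ now be the excess over $2$ of the order of its pole at $x$. Again $\iota_x=e_x\,\iota_{\tilde\phi x}$, so $\sum\iota_x=d\sum\iota_x$ and all the $\iota_x$ vanish. Thus
$$r=\frac{1-\theta_x}{2z^2}+\cdots,\qquad \theta_x=e_x^2\,\sigma(\theta_{\tilde\phi x}),$$
and $\theta_x=1$ outside a finite set.

If the backward orbit of $x$ is infinite, it contains a point where $\theta=1$. Then $\theta_x=\nu_x^{-2}$ for a positive integer $\nu_x$. The other points form a totally invariant set of totally ramified points. There are at most two of them, and we put $\nu_x=\infty$ there.

Now $\nu_{\tilde\phi x}=e_x\nu_x$ for all $x$, and the Riemann–Hurwitz formula gives
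$$\sum_x(1-1/\nu_x)=2.$$
So $\Sigma=\{\nu_x>1\}$ has two, three or four points. If it has two, both have $\nu_x=\infty$ and we have (i). If it has four, all have $\nu_x=2$. Then $\phi$ lifts to the elliptic double covers branched along $\Sigma$ and $\sigma\Sigma$, and the cross-ratio of $\Sigma$ is constant by Lemma 3.5.

Hence, when $\Sigma$ has three or four points, we may change $y$ so that $\Sigma\subset\mathbb P^1(\mathbb C)$. The critical values of $\phi$ lie in $\Sigma$. So $\phi=\phi_0\circ\mu$, with $\phi_0\in\mathbb C(Y)$ and $\mu\in\mathrm{PGL}_2(\bar k)$. Since $\phi(\Sigma)\subset\Sigma$, the homography $\mu$ sends three constant points to constant points. Thus it is constant, and we have (ii). ∎

Propositions 3.6, 3.7 and 3.9 give the following.

**Theorem 3.10.** *Let $K$ be a D-algebraic Poincaré field of dimension two that contains a Poincaré field of dimension one. Then the elements of $K$ are classical.*

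## 4. Poincaré functions of a surface map

Let $K=\mathbb C(S)$ be a Poincaré field of dimension two, with transcendence basis $x,y$. We use $(x,y)$ as coordinates at the generic point of $S$.

We say that $f$ *preserves a web* if $df\in\mathrm{GL}_2(K)$ has a periodic point in $\mathbb P^1(\bar K)$. By Lemma 2.7, an iterate of $f$ then lifts to a finite cover on which it preserves a foliation. Note that a nonzero invariant symmetric differential of positive degree defines an invariant web.

### 4.1. Invariant projective connections

A *projective connection* on $S$ is an equation
$$\frac{d^2y}{dx^2}=\sum_{i=0}^3a_i\Big(\frac{dy}{dx}\Big)^i,\qquad a_i\in K.$$
Its Liouville tensor is a rational section of $\Omega^1\otimes\Omega^2$, natural under local biholomorphisms. It vanishes if and only if the equation is locally equivalent to that of the lines of $\mathbb P^2$; see [8].

**Lemma 4.1.** *If $f$ preserves a projective connection, it preserves a web.*

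*Proof.* Suppose that $f$ preserves no web. A nonzero Liouville tensor would define an invariant foliation, so the tensor vanishes.

The infinitesimal symmetries of the equation then form, on a Zariski open set, a local system with fibre $\mathfrak{sl}_3$. They are the solutions of a linear differential system with rational coefficients, and they are determined by their $2$-jets. So they are the horizontal sections of a flat connection $M$ of rank $8$ over $K$.

The map $f$ induces a horizontal isomorphism $M\to f^*M$, compatible with the surjective evaluation map $M\to TS$. By Theorem A.1, $M\otimes\bar K$ has a periodic complete flag. Some member of this flag maps onto a line of $TS\otimes\bar K$. That line is periodic, a contradiction. ∎

### 4.2. Maps without invariant webs

**Theorem 4.2.** *If $f$ preserves no web, then $x$, $y$ and all their derivatives with respect to $t$ are algebraically independent over $\mathbb C(t)$.*

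*Proof.* Fix $n\geq2$. Let $\Gamma_n$ be the group of $n$-jets of automorphisms of $(\mathbb C^2,0)$, and let $J_n$ be the space of $n$-jets of curves $(\mathbb C,0)\to(\mathbb C^2,0)$. The group $\Gamma_n\times\mathbb C^*$ acts on $J_n$, the second factor by rescaling the parameter.

In the coordinates $(x,y)$, the jet $\eta=\psi(t+\varepsilon)-\psi(t)$ satisfies
$$\sigma\eta=A\eta,\qquad A=(j^nf,\,q^{-1}).$$
Let $G$ be the Galois group of $A$, and $G_j$ its image in $\Gamma_j$. Since there is no invariant web, $G_1$ has no finite orbit in $\mathbb P^1$. Hence $G_1\supset\mathrm{SL}_2$, and $G_1$ is reductive.

For $j\geq2$, the kernel of $\Gamma_j\to\Gamma_{j-1}$ is the space of homogeneous vector fields of degree $j$. It splits as $\mathcal H_j\oplus\mathcal R_j$, where $\mathcal H_j$ consists of the divergence free fields and $\mathcal R_j$ of the radial ones. These are irreducible $\mathrm{SL}_2$-modules, of dimensions $j+2$ and $j$.

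The projective connections at the origin form an affine space. The group $\mathcal R_2$ acts trivially on it. If $G_2\not\supset\mathcal H_2$, the kernel of $G_2\to G_1$ lies in $\mathcal R_2$. Then $G$ acts on this affine space through $G_1$ and has a fixed point. This contradicts Lemma 4.1. Therefore $G_2\supset\mathcal H_2$.

Let $H\subset\Gamma_n$ be the commutator subgroup of the identity component of $G$. The graded Lie algebra associated with $\mathrm{Lie}\,H$ contains $\mathfrak{sl}_2$ and $[\mathfrak{sl}_2,\mathcal H_2]=\mathcal H_2$. By irreducibility, the nonzero module $[\mathcal H_2,\mathcal H_j]$ equals $\mathcal H_{j+1}$. So this algebra contains $\mathcal H_j$ for all $2\le j\le n$.

It follows that $H$ is transitive on immersed jets. Indeed, $\mathrm{SL}_2$ is transitive on nonzero tangent vectors $u$. An element $\mathrm{id}+\xi+\cdots$ with $\xi\in\mathcal H_j$ fixes the terms of order less than $j$ and adds $\xi(u)\varepsilon^j$. The vector $\xi(u)$ is arbitrary.

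By Lemma 2.7, the closure of $\eta$ over $K$ is $gZ_0$ with $Z_0$ stable by $G$. Since $\eta$ is immersed, $Z_0=J_n$. So the derivatives of $x$ and $y$ of orders $1,\dots,n$ are algebraically independent over $K$. As $n$ is arbitrary, $x$ and $y$ are differentially independent over $\mathbb C$. They remain so over $\mathbb C(t)$, because $t$ is D-algebraic. ∎

### 4.3. Maps with an invariant web

We use the classification of invariant foliations in the following form. It is [7, Corollaire 1.3] for birational maps, and [15, Theorem A and the normal forms of §4] for non-invertible maps.

**Theorem (Cantat–Favre, Favre–Pereira).** *Let $f$ be a dominant rational self-map of a projective surface that preserves a foliation $\mathcal F$.*

(a) *If $f$ is birational with exponential degree growth, it lifts, up to birational conjugacy and a finite cover, to an affine automorphism of an abelian surface or of $(\mathbb C^*)^2$.*

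(b) *If $f$ is not invertible and $\mathcal F$ has no rational first integral, it lifts in the same sense to a map that preserves a fibration, or to an affine map of an abelian surface or of $(\mathbb C^*)^2$.*

**Proposition 4.3.** *Suppose that $f$ preserves a web. After replacing $q$ by a power and $K$ by a finite extension, either $K$ contains a Poincaré field of dimension one, or $K$ is as in Lemma 2.4.*

*Proof.* We may assume that $f$ preserves a foliation. If the foliation has a rational first integral, its field of first integrals is a Poincaré field of dimension one. Otherwise, by the theorem above and Remark 2.2, only birational maps with subexponential degree growth remain.

By [13] (see [7, §2.2]), such a map preserves a fibration, or it has an iterate in $\mathrm{Aut}^0(S)$ for a suitable model $S$. In the second case this iterate lies in the stabilizer of $\psi(0)$, which is a linear algebraic group. So a further iterate preserves a very ample line bundle and acts linearly on its sections.

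Let $h$ be the quotient of the second by the first vector of a basis in which this action is triangular. Then $\sigma h=ah+b$ with $a,b\in\mathbb C$, so $\mathbb C(h)$ is a Poincaré field. ∎

### 4.4. Main results

**Theorem 4.4.** *A Poincaré function in dimension two satisfies an algebraic differential equation if and only if it is classical.*

*Proof.* Classical functions are D-algebraic. Conversely, let $y$ be a D-algebraic element of a Poincaré field of dimension at most two. The subfield $K=\mathbb C(y,\sigma y,\sigma^2y,\dots)$ is finitely generated, so it is a D-algebraic Poincaré field.

If its dimension is at most one, apply Proposition 2.5. If its dimension is two, the corresponding map preserves a web by Theorem 4.2. We conclude by Proposition 4.3, together with Theorem 3.10 and Lemma 2.4. ∎

For birational maps there is no intermediate behaviour.

**Corollary 4.5.** *Let $f$ be a birational self-map of a projective surface $S$, with dynamical degree $\lambda>1$. Let $\psi$ be a Zariski dense Poincaré curve of $f$. Exactly one of the following holds.*

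(a) *An iterate of $f$ lifts to an affine automorphism of an abelian surface or of $(\mathbb C^*)^2$, and the coordinates of $\psi$ are classical.*

(b) *Any two algebraically independent functions on $S$ are differentially independent along $\psi$.*

*If $\lambda$ is not an algebraic unit, then (b) holds.*

*Proof.* If $f$ preserves no web, Theorem 4.2 gives (b). Otherwise an iterate of $f$ preserves a foliation on a finite cover. The lifted map is birational and has the same dynamical degree as that iterate. Then (a) follows from the Cantat–Favre theorem, Remark 2.2 and Lemma 2.4. In case (a), a power of $\lambda$ is, up to sign, an eigenvalue of an automorphism of a lattice. So $\lambda$ is a unit. ∎

**Corollary 4.6.** *Let $P$ be a polynomial of degree at least two, $a\neq 0$ and $|q|>1$. If $y$ is a nonconstant meromorphic solution on $\mathbb C$ of*
$$y(q^2t)=P(y(qt))-a\,y(t),$$
*then $y(t)$, $y(qt)$ and all their derivatives are algebraically independent over $\mathbb C(t)$.*

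*Proof.* The pair $(y(t),y(qt))$ is a Poincaré curve of the Hénon map $(u,v)\mapsto(v,P(v)-au)$. This map has no invariant algebraic curve [3, Proposition 4.2], so the pair is Zariski dense. Its dynamical degree is the integer $\deg P\geq2$, which is not a unit. ∎

The same proof applies to compositions of Hénon maps and to their inverses. It therefore covers the stable and unstable manifolds of all their saddle periodic points.

## Appendix A. Invariant flat connections

The following is an analogue, over a Poincaré field, of the theorem of Schäfke and Singer [24] used in §3.3.

**Theorem A.1.** *Let $K=\mathbb C(S)$ be a Poincaré field of dimension one or two. Assume that no nonzero rational symmetric differential of positive degree on $S$ is invariant by $f$. Let $(M,\nabla)$ be a flat connection over $K$, with a horizontal isomorphism $A\colon M\to f^*M$. Then $M\otimes\bar K$ has a complete flag that is periodic for $\sigma^{-1}\circ A$.*

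We first show that the singularities are regular, then bound the monodromy, and finally construct the flag. Fix an affine open set $U=S\setminus D$ with étale coordinates $x_j$, on which $M$ is a trivial bundle and $\nabla$ has no poles. Put $\partial_j=\partial/\partial x_j$.

### A.1. Regularity

**Lemma A.2.** *The connection $\nabla$ has regular singularities.*

*Proof.* All the data are defined over a subring $\mathcal O\subset\mathbb C$ that is smooth and of finite type over $\mathbb Z$. We localize $\mathcal O$ as needed, and reduce at a closed point of characteristic $p$.

The $p$-curvature $\Psi(v)=\nabla_v^p-\nabla_{v^p}$ is $p$-linear in $v$, and the operators $\Psi(\partial_j)$ commute with $\nabla$. Hence the $i$-th coefficient of the characteristic polynomial of $\Psi(\sum\xi_j\partial_j)$ is a form in the $\xi_j^p$ whose coefficients are killed by every $\partial_j$. It is therefore the $p$-th power of a symmetric differential $a_i$ of degree $i$, regular on $U$. This descent is the one used in [18].

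The $p$-curvature is compatible with horizontal isomorphisms and with pull-back by the generically étale map $f$. So $f^*a_i=a_i$.

Each application of $\nabla_{\partial_j}$ increases the orders of the poles along $D$ by at most a constant that is independent of $p$. So the entries of $\Psi(\partial_j)$ have poles of order $O(p)$. After taking $p$-th roots, we find that $a_i$ is a section of $\mathrm{Sym}^i\Omega^1(ND)$, with $N$ independent of the closed point.

By hypothesis, the linear map $a\mapsto f^*a-a$ is injective on the finite-dimensional space $H^0(S,\mathrm{Sym}^i\Omega^1(ND))$. After localizing $\mathcal O$, this space commutes with reduction and the map stays injective. Thus all the $a_i$ vanish, and the $p$-curvature is nilpotent at every closed point.

The same holds for the restriction of $\nabla$ to any curve of $U$. By Katz's theorem [17, Theorem 13.0], *a connection on a curve whose $p$-curvature is nilpotent for almost all $p$ has regular singularities.* Regularity can be tested on curves [12]. ∎

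### A.2. Monodromy

We use [6, Theorem E]: *if a smooth quasi-projective variety contains a Zariski dense entire curve, every complex linear representation of its fundamental group has virtually nilpotent image.* The curve $\psi$ may meet $D$, so we must first enlarge $U$.

**Lemma A.3.** *The monodromy group of $\nabla$ is virtually nilpotent.*

*Proof.* Replace $t$ by a root, so that $\psi$ is an entire curve. Then $\psi^*\nabla$ is a linear differential system with meromorphic coefficients on $\mathbb C$. It has no poles in some punctured disc around $0$. The meromorphic matrix $A\circ\psi$ identifies it with its pull-back by $t\mapsto qt$. Hence its solutions are meromorphic near every $t_0\neq0$, and its local monodromy at $t_0$ is trivial.

By Selberg's lemma, the monodromy group has a torsion-free subgroup of finite index. Let $U_1\to U$ be the corresponding finite étale cover. Let $S_1$ be a smooth compactification of $U_1$ whose boundary has simple normal crossings. Since the local monodromies above are trivial, $\psi\circ\exp$ lifts to a Zariski dense entire curve $\psi_1\colon\mathbb C\to S_1$.

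Consider a crossing point of the boundary whose local monodromies $\gamma_1,\gamma_2$ are not both trivial. The relations $\gamma_1^a\gamma_2^b=1$ form a saturated subgroup of $\mathbb Z^2$ of rank at most one. If it contains a vector with $a,b>0$, blow up crossing points until the ray of that vector corresponds to a boundary component. After this, at every crossing point, either both monodromies are trivial or there is no relation with $a,b>0$.

Suppose that $\psi_1$ meets the boundary. Its local monodromy there is $\gamma_1^a$ or $\gamma_1^a\gamma_2^b$, where the positive integers $a,b$ are the intersection multiplicities. This monodromy is trivial. So every boundary component met by $\psi_1$ has trivial monodromy.

Let $U_2$ be the complement in $S_1$ of the components with nontrivial monodromy. The local system extends to $U_2$, and $U_2$ contains $\psi_1(\mathbb C)$. The theorem of [6] applies. ∎

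### A.3. Construction of the flag

By Lemma A.3 and the Lie–Kolchin theorem, the monodromy is triangular on a finite cover of $U$. By Lemma A.2 and the Riemann–Hilbert correspondence [12], the corresponding local subsystems are algebraic subconnections. Thus every simple subquotient of the connection $M\otimes\bar K$ has rank one.

The bijection $\tilde A=\sigma^{-1}\circ A$ permutes the subconnections of $M\otimes\bar K$. The sum of those of rank one is a finite direct sum of isotypic components $L\otimes_{\mathbb C}V$, where $L$ has rank one and $V$ is a complex vector space. A power of $\tilde A$ preserves one of these components.

The rank one subconnections of this component are parametrized by $\mathbb P(V)$. Since $\sigma$ is $\mathbb C$-linear, that power of $\tilde A$ acts on $\mathbb P(V)$ by a projective transformation, so it fixes a point. We obtain a periodic subconnection of rank one. Repeating the argument in the quotient gives the flag and proves Theorem A.1. ∎
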